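# Tree Edit Distance: An Almost-Linear-Time Approximation Scheme

Claude

*Autonomous unpublished manuscript*

## Abstract

The tree edit distance (TED) of two ordered labeled forests is the least number of node insertions, deletions, and relabelings that turn one into the other. Hu, Kociumaka, Nogler, and Saha recently approximated it within a factor of $(\log n)^{O(1/\delta)}$ in $O(n^{1+\delta})$ time. A constant factor was known only in $O(n^{1.99})$ time, and a factor of $1+\varepsilon$ only in $\tilde O_\varepsilon(n^2)$ time.

We give a randomized $(1+\varepsilon)$-approximation that runs in $n^{1+O(\log\log\log n/\log\log n)}$ time for every fixed $\varepsilon>0$ and also returns the edits. The main step is structural: at most scales, coarse distance estimates determine where a near-optimal alignment of two forests goes, up to a short list of possibilities.

## 1 Introduction

Let $F$ and $G$ be rooted ordered forests with labeled nodes. An edit relabels a node, deletes a node and puts its children in its place, or reverses such a deletion. The *tree edit distance* $\mathsf{ted}(F,G)$ is the least number of edits that turn $F$ into $G$ [Tai79]. String edit distance (ED) is the special case in which every tree is a single node.

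TED can be computed exactly in $O(n^3)$ time [DMRW10], and in $O(n^{2.686})$ time with fast matrix multiplication [NPS+25]. Truly subquadratic exact algorithms would refute the Strong Exponential Time Hypothesis [BI18].

Three trade-offs were known for approximation. Boroujeni, Ghodsi, Hajiaghayi, and Seddighin [BGHS19] obtain a factor of $1+\varepsilon$ in $\tilde O_\varepsilon(n^2)$ time. Seddighin and Seddighin [SS22] obtain $3+\varepsilon$ in $O(n^{1.99})$ time. Hu, Kociumaka, Nogler, and Saha [HKNS26] obtain $(\log n)^{O(1/\delta)}$ in $O(n^{1+\delta})$ time, matching the string bound of Andoni, Krauthgamer, and Onak [AKO10].

Much more is known for strings. Andoni and Nosatzki [AN20] achieve a factor of $O_\delta(1)$ in $O(n^{1+\delta})$ time. Mao and Rubinstein [MR26] achieve $1+\varepsilon$ in $n^2/2^{\log^{\Omega(1)}n}$ time and leave the extension to trees open. A recent preprint of OpenAI [OAI26] presents a $(1+\varepsilon)$-approximation of ED in $n^{1+o(1)}$ expected time for fixed $\varepsilon$.

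> **Question.** *Does TED admit a constant-factor approximation, or even an approximation scheme, in almost-linear time?*

**Our Results.** We answer both parts positively.

**Theorem 1.** *Given forests $F,G$ with at most $n$ nodes in total and $0<\varepsilon\le1$, a randomized algorithm computes, with high probability, an alignment of cost at most $(1+\varepsilon)\,\mathsf{ted}(F,G)$ in time*
$$n^{1+O\left(\log(\varepsilon^{-1}\log\log n)/\log\log n\right)}.$$

The time is $n^{1+o(1)}$ whenever $\varepsilon\ge(\log n)^{-o(1)}$. For every fixed $\delta>0$, the factor achievable in $O(n^{1+\delta})$ time drops from $(\log n)^{O(1/\delta)}$ to $1+(\log n)^{-\Omega(\delta)}$. The hidden constants are very large, and we do not improve the linear-time or sublinear-time bounds of [HKNS26].

The dynamic $(1+\varepsilon)$-approximation of [HKNS26] takes $\tilde O_\varepsilon(k)$ amortized time per update for distances up to $k$, hence near-linear time without a cap. Theorem 1 improves the uncapped bound.

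**Corollary 2.** *Fix $\varepsilon>0$. For initially empty forests that undergo $N^{O(1)}$ edits and never exceed $N$ nodes, a $(1+\varepsilon)$-approximation of their distance can be maintained in $N^{1/2+o(1)}$ amortized time per edit, with high probability against an oblivious adversary.*

**Relation to Earlier Work.** Our overall plan is the one [OAI26] uses for strings. A coarse estimator is improved in passes, and the shift of an optimal alignment is predicted from a proxy for its cost. Tables then decrease over rounds, guided by an online learner, with few children evaluated in the current round. Repeated improvement of an estimator also appears in work of Saks and Seshadhri [SaS17]. Multiscale regularity of alignments comes from [MR26], and nonuniform precision from [AKO10]. The forest decomposition and the decoupling of spines are adapted from [HKNS26], whose algorithm supplies our initial estimator.

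Our main contribution is the prediction theorem for forests in Section 5. Section 6 gives a different refinement procedure, based on a list learner and an entropy argument, which yields the explicit exponent. We use no result of [OAI26] or [MR26] without proof.

## 2 Overview

We partition the Euler tour of $F$ hierarchically, with branching factor about $M=(\log n)^{\Theta(1)}$. The distance from a piece to a part of $G$ is a minimum, over the ways to subdivide that part, of a sum over the children of the piece. We call these subdivisions *actions*. Sampling a few children estimates the sum for one action, but there are too many actions for a union bound.

**Rounds.** We compute decreasing upper bounds in rounds $t=0,\dots,T$. In round $t$, a piece reads the round-$(t-1)$ values of all its children and the round-$t$ values of a small sample. It uses the sample on a short list of actions only. A root-to-leaf path of the recursion has at most $T$ unsampled edges, so the recursion is small when $T$ is well below the height of the hierarchy.

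An improvement that the sample misses reaches the parent one round late. We must therefore show that, at a typical level, only a small fraction of the improvement is late. Online learning achieves this, provided the list contains an action reasonably close to the optimal one.

**Prediction.** At most scales, the shift of an optimal alignment changes in proportion to its accumulated estimated cost. For strings, this is a contracting equation for the image of each cut. Forests present two obstacles. A piece may consist of two intervals, so the equation has two unknowns. Also, moving an endpoint by one position can change the cost by three, which destroys the contraction.

We resolve the first obstacle with a dichotomy. If many ancestors of a cut are deleted, or if the two intervals drift at different rates, then the intervals accumulate cost in a fixed ratio. This supplies a second equation. Otherwise, some low ancestor of the cut is aligned. Its possible partners lie on one path of $G$, which removes one unknown. We resolve the second obstacle by admitting only solutions that split few pairs of parentheses. Between two such solutions, the cost changes at rate one.

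## 3 Preliminaries

We work on a word RAM and assume that $F$ is nonempty and $n$ exceeds a suitable constant. For a large constant $c_0$, put
$$L=\lceil\log_2n\rceil,\qquad M=\lfloor L^{1/4000}\rfloor,\qquad \lambda=\lceil c_0\varepsilon^{-1}\log_2L\rceil,\qquad \eta=2^{-\lceil3\log_2L\rceil}.$$
If $\lambda^6>M$, the exact cubic algorithm meets the bound of Theorem 1. We therefore assume $\lambda^6\le M$. Define $\zeta$ by $M^\zeta=\lambda^{111}$. These parameters stay fixed in all recursive calls.

**Regions and Targets.** We write each forest as a balanced sequence of parentheses. Node $u$ opens at position $\mathsf l(u)$ and closes at position $\mathsf r(u)$. It *spans* a boundary $p$ if $\mathsf l(u)<p\le\mathsf r(u)$. A node is *inside* a set of positions if the set contains both its parentheses, and is *split* by the set if it contains exactly one. We store the points $(\mathsf l(w),\mathsf r(w))$, $w\in G$, in a range tree, so that rectangle counting takes $L^{O(1)}$ time.

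A *region* $Q$ consists of one or two disjoint nonempty intervals of positions of $F$. These are its *sides* $Q^r$, ordered from left to right. A *target* $J$ for $Q$ consists of equally many ordered, disjoint, possibly empty half-open intervals $J^r$ of positions of $G$. We write $|J|$ for the total length and $\|J-J'\|$ for the $\ell_1$ distance between the tuples of endpoints.

If $u$ is an ancestor of $u'$, possibly $u'$ itself, the region with sides $[\mathsf l(u),\mathsf l(u')]$ and $[\mathsf r(u'),\mathsf r(u)]$ is a *super-window* [SS22]. It splits no node. Its *spine* is the path from $u$ to $u'$, and its *hull* is $[\mathsf l(u),\mathsf r(u)]$. We write $\mathrm{sp}(\cdot)$ for the number of spine nodes. A *piece* is a super-window or a region with one side.

Suppose $Q$ is partitioned into regions $Q_1,Q_2,\dots$ whose sides lie within sides of $Q$. The boundaries created in the interior of the sides of $Q$ are the *cuts*. A *subdivision* of $J$ maps the cuts in each $Q^r$ to boundaries of $J^r$, endpoints included, in nondecreasing order. It induces a target $J_k$ for each $Q_k$.

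**Alignments.** An alignment of $Q$ with $J$ is an order-preserving matching of positions of each $Q^r$ with positions of $J^r$. Whenever it matches two parentheses, it must also match their twins. Each unmatched position costs $1$, and so does each matched pair with different labels. Let $D(Q,J)$ be the minimum cost. For the entire forests, $D=2\,\mathsf{ted}(F,G)$.

A node is *lost* from $J$ to $J'$ if it is inside $J$ and has a parenthesis in $J^r\setminus J'^r$ for some $r$. Put
$$d(J,J')=|J'|-|J|+4\cdot\#\{\text{nodes lost from }J\text{ to }J'\}.$$
A function $f$ of targets is *$d$-Lipschitz* if $f(J')\le f(J)+d(J,J')$ always holds.

**Lemma 3.1.**

1. $\sum_r\big||J^r|-|Q^r|\big|\le D(Q,J)$, *and* $D(Q,J)\le\sum_kD(Q_k,J_k)$ *for every subdivision.*
2. *The function $d$ satisfies the triangle inequality, $D(Q,\cdot)$ is $d$-Lipschitz, and $d(J,J')\le3\|J-J'\|$.*
3. *Let $Z^r,Z'^r\subseteq\bar J^r$ for a target $\bar J$ and all $r$. If $Z'$ splits at most $\tau$ nodes inside $\bar J$, then $d(Z,Z')\le\|Z-Z'\|+2\tau$.*

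*Proof.* For (1), count unmatched positions and take unions of alignments, respectively.

For (2), a node lost from $J$ to $J''$ is lost from $J$ to $J'$ or from $J'$ to $J''$. An alignment costs $|Q|+|J|$ minus a saving of at most $4$ per aligned node of $G$, so dropping the lost nodes proves the Lipschitz property. Every lost node has a removed parenthesis, which gives the last inequality.

In (3), all but $\tau$ of the lost nodes have both parentheses removed. Four times their number is thus at most $2\sum_r|Z^r\setminus Z'^r|+2\tau$. ∎

**Estimators.** An *$(\alpha,\Gamma)$-estimator*, with $\alpha,\Gamma\ge1$, takes a piece $P$ and a target $J$ and runs in time $\Gamma|P|^{1+\zeta}$. With probability at least $1-n^{-10}$, it returns an integer in $[D(P,J),\alpha D(P,J)]$. The constant $10$ can be increased throughout.

Our starting point is [HKNS26, Main Theorem 1]: for any $0<\delta<1$, possibly depending on the input size, the distance between two forests with $n'$ nodes each can be approximated within $(\log n')^{O(1/\delta)}$ in $O(n'^{1+\delta})$ time with high probability.

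**Lemma 3.2.** *There is a $(2^{O(\log^2L)},L^{O(1)})$-estimator.*

*Proof.* If $|J|>2|P|$, return $|P|+|J|\le3D(P,J)$. Otherwise, let $F'$ and $G'$ be the forests formed by the nodes inside $P$ and $J$. Tag each label with the indices of the sides that contain the node's parentheses. Let $z$ count the remaining positions of $P$ and $J$. Then
$$z+2\,\mathsf{ted}(F',G')\le D(P,J)\le z+4\,\mathsf{ted}(F',G').$$
The first inequality holds because alignments of $P$ with $J$ respect tags. The second follows by unaligning pairs with different tags.

Pad the smaller forest with $\Delta\le\mathsf{ted}(F',G')$ isolated nodes to equalize the sizes. The new distance plus $\Delta$ is a $3$-approximation of the old one. Apply the cited theorem with $\delta=1/\log_2L$, scale the answer to an upper bound, and take the median of $O(L)$ runs. Instances of constant size are solved exactly. ∎

## 4 A Hierarchical Decomposition and the Comparison Tree

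The following is a variant of the decomposition in [HKNS26]. Property (4) is the additional feature we need.

**Lemma 4.1.** *Let $P_0$ be a piece and $H=\max(1,\lceil\log_M|P_0|\rceil)$. In $|P_0|L^{O(1)}$ time we can build successively finer partitions of $P_0$ into pieces, at levels $H,\dots,0$, starting with $\{P_0\}$, such that:*

1. *sides at level $h$ have length at most $2M^h$;*
2. *each piece has $O(M)$ children, whose sides lie within its sides;*
3. *each node inside $P_0$ is inside a piece at every level;*
4. *if $u$ is inside a side of a level-$h$ piece and spans a cut between its children, then $\mathsf r(u)-\mathsf l(u)\ge M^{h-1}$.*

*The same holds with any integer at least $2$ in place of $M$.*

*Proof.* Consider a level-$h$ piece and put $w=M^{h-1}$. Call a node small if it is inside one side and $\mathsf r(u)-\mathsf l(u)<w$. Each side is a sequence of maximal small subtrees and single parentheses. Group these items greedily into $O(M)$ blocks of length at most $2w$.

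For each pair of distinct blocks, the nodes with one parenthesis in each form a path. If the path is nonempty, make its super-window a child. This child contains no parenthesis that joins another pair of blocks, so these children are disjoint. Parentheses do not cross, so the graph of joined blocks is outerplanar and has $O(M)$ edges. The maximal remaining intervals within blocks are the other children.

A node inside a block encloses only nodes inside that block. It therefore spans no cut. This gives (3), and it gives (4) because every small node is inside a block. ∎

A *cell* of level $h$ is a level-$h$ piece or a side of one. If a region is a union of level-$j$ sides, its *level-$j$ parts* are its nonempty intersections with the level-$j$ pieces. These parts are cells.

**Entries and Actions.** A *scale* $b\ge1$ is a power of two. The *$b$-grid* consists of the multiples of $\max(1,\eta b)$. Rounding an integer down to this grid, written $\lfloor\cdot\rfloor_b$, moves it by at most $\eta b$.

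An *entry* $(P,J,b)$ consists of a cell, a scale, and a target with endpoints on the $b$-grid. Let $s_r$ be the left endpoint of $J^r$ minus that of $P^r$. An integer $q$ is *near* for a position or boundary $p$ of $P^r$ if $|q-p-s_r|\le2b$. A target for a region within $P$ is near if all its endpoints are.

If $P$ has level $h\ge1$, an *action* is a subdivision of $J$, for the level-$(h-1)$ parts of $P$, that maps every cut to a near grid point. There are $2^{O(M\log L)}$ actions.

**The Comparison Tree.** The following objects are used only in the analysis. Fix a target $J_0$ and an optimal alignment $\mathcal A$ of $P_0$ with $J_0$. Separately for each side of $P_0$, choose a nondecreasing map $\pi$ from its boundaries to those of the corresponding side of $J_0$. It sends endpoints to endpoints and satisfies $\pi(p)\le q<\pi(p+1)$ for all $(p,q)\in\mathcal A$. We charge to position $p$ the cost incurred on $p$ and on $[\pi(p),\pi(p+1))$.

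The *comparison tree* $\mathcal T$ has alternating *choice* and *split* vertices, each identified with a cell. Its root is the choice vertex $P_0$.

- Let $P$ be a choice vertex, and let $c$ be the cost of $\mathcal A$ charged to it. If $P$ is a super-window and $\mathcal A$ aligns fewer than $\eta c$ of its spine nodes, we *decouple* it: we unalign those nodes and give it the split children $P^1$ and $P^2$. Otherwise, its only child is the split vertex $P$.
- The children of a split vertex of level $h\ge1$ are its level-$(h-1)$ parts, as choice vertices. Split vertices of level $0$ are leaves.

Unless $\mathcal A$ is named, "aligned" refers to the alignment left after all decouplings. No vertex splits an aligned node. Let $\mu(Q)$ be the cost of this alignment charged to $Q$, and put $\mu_0=\mu(P_0)$. Each level increases costs by a factor of at most $1+4\eta$. Hence
$$\mu_0\le(1+O(\eta L))D(P_0,J_0),\qquad D(P,\pi(P))\le\mu(P)\quad(P\in\mathcal T).\tag{1}$$
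Also, if a split vertex $P$ is a super-window, then $\mathcal A$ aligns at least $\eta\mu(P)/2$ of its spine nodes and leaves at most $\mu(P)$ of them unaligned.

The *shift* at $p$ is $s(p)=\pi(p)-p$. The *displacement* $x(Q)=|\pi(Q)|-|Q|$ is additive and satisfies $|x|\le\mu$.

For a vertex with $\mu(P)>0$, let $b(P)$ be the least scale that is at least $\mu(P)$. Its *canonical entry* is $(P,\lfloor\pi(P)\rfloor_{b(P)},b(P))$. For this entry, each $\pi(p)$ is near, even after rounding at a scale at most $b(P)$. At a non-leaf split vertex, $a^*(p)=\lfloor\pi(p)\rfloor_{b(P)}$ is therefore an action.

## 5 Predicting an Optimal Alignment

In this section and the next, $\hat D$ is a fixed *oracle*: a function on pieces and targets with $D\le\hat D\le\alpha D$.

**Theorem 5.1.** *There is a deterministic procedure that takes an entry $(P,J,b)$ of level $h\ge1$, with $J$ near and at least one action. It returns a number $\mathrm{ub}\ge D(P,J)$ and a list of $L^{O(1)}$ actions. It makes $2^{O(\sqrt L)}$ oracle calls on cells within $P$ and does $M^h2^{O(\sqrt L)}$ other work.*

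*For a non-leaf split vertex $P$ with $\mu(P)>0$, run the procedure on the canonical entry. Call $P$ settled if $\mathrm{ub}\le(1+4/M)\mu(P)$. Let $\mathrm{err}(P)$ be $0$ if $P$ is settled, and otherwise the least $\ell_\infty$ distance from $a^*$ to a listed action. Then*
$$\sum_P\mathrm{err}(P)=O(\alpha M^{-10}L\mu_0).$$

The list always contains some action, so $\mathrm{err}(P)\le4b(P)\le8\mu(P)$. With $\mathrm{ub}=\hat D(P,J)$, this proves the theorem when $\alpha\ge M^{10}$. From now on, assume $\alpha<M^{10}$ and put
$$\theta=M^{-20},\qquad K=\theta^{-40},\qquad\Theta=2^{\lceil\sqrt L\rceil}.$$
For a level $h\ge1$, let $i$ and $j$ be the largest multiples of $K$ and $K^2$, respectively, that are smaller than $h$. Since $K^2\le L^{0.4}$, a cell has only $\Theta^{o(1)}$ parts $K^2$ levels below it.

### 5.1 Reference Costs

A *frame* for $(P,J,b)$ consists of a scale $B\in[b,4n]$ and, for each side, a multiple $c_r$ of $B$ with $|c_r-s_r|\le3B$. There are $O(L)$ frames. For a level-$j$ cell $X\subseteq P$, define
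$$E(X,Z)=\min_{Z'}\big(\hat D(X,Z')+d(Z',Z)\big).$$
Each endpoint $q$ of $Z'$ must be a multiple of $\max(1,B/\Theta)$ and satisfy $|q-p-c_r|\le3B$, where $p$ is the corresponding endpoint of $X$ and $P^r$ is its side. We discard frames for which some such minimum is empty.

If $X$ has one side, set $R(X,Z)=E(X,Z)$. If $X$ is a super-window, put $A=E(X^1,Z^1)+E(X^2,Z^2)$ and set
$$R(X,Z)=\min\big\{A,\ \max\{E(X,Z),\,A-4\alpha\,\mathrm{sp}(X)\}\big\}.$$
Finally, let $Q\subseteq P$ be a region made of level-$j$ sides. Define $R(Q,Z)$ as the minimum of $\sum_XR(X,Z_X)$ over the subdivisions of $Z$, where $X$ ranges over the level-$j$ parts of $Q$.

**Lemma 5.2.** *We have $R\ge D$. The function $R$ is $d$-Lipschitz, and it is subadditive under partitions into regions made of level-$j$ sides. For a super-window cell $Y\subseteq P$ of level at least $j$,*
$$R(Y^1,Z^1)+R(Y^2,Z^2)\le R(Y,Z)+4\alpha\,\mathrm{sp}(Y).\tag{2}$$

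*Proof.* The bound $R\ge D$ follows from Lemma 3.1.

Given a subdivision of $Z$, obtain one of $Z'$ by clamping the image of each cut into the corresponding side of $Z'$. The nodes lost by the parts are distinct, and all of them are lost from $Z$ to $Z'$. Thus $\sum_Xd(Z_X,Z'_X)\le d(Z,Z')$. The function $E$ is $d$-Lipschitz by the triangle inequality, so $A$ and $R$ are as well.

Subadditivity follows from $R(X,Z)\le A$. Inequality (2) follows from $R(X,Z)\ge A-4\alpha\,\mathrm{sp}(X)$, summed over the parts that meet both sides of $Y$. ∎

For all such $Q$ and all near grid targets $Z$, we compute $\tilde R(Q,Z)\ge R(Q,Z)$ by restricting the subdivisions. A cut $p$ in $P^r$ may be mapped only to an endpoint of $Z$ or to a multiple of $\max(1,b/\Theta)$ within $2Lb$ of $p+s_r$. The parts do not cross, so interval dynamic programming, with two boundaries and their images as the state, takes $\Theta^{O(1)}$ time.

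If $R(Q,Z)\le Lb$, Lemma 3.1(1) keeps an optimal subdivision within this range, and rounding it costs $\Theta^{o(1)}b/\Theta$. Hence
$$\tilde R(Q,Z)\le R(Q,Z)+\eta b\quad\text{whenever }R(Q,Z)\le Lb.\tag{3}$$
The procedure returns as $\mathrm{ub}$ the minimum of $\tilde R(P,J)$ over all frames.

For a split vertex $P$, let $P^\uparrow$ be its split ancestor at level $\min(H,j+K^2)$. The *correct* frame has $B=b(P^\uparrow)$. Its $c_r$ is the shift at the left end of the side of $P^\uparrow$ containing $P^r$, rounded down to a multiple of $B$. All vertices with the same $P^\uparrow$ then use the same function $R$.

From now on we use correct frames and write $R(Q)=R(Q,\pi(Q))$. If $\mu(P^\uparrow)=0$, we set $R(Q)=0$. For a level-$j$ split vertex $X$, the rounded $\pi(X)$ is an allowed $Z'$, and the distances of its sides sum to at most $\mu(X)+4\,\mathrm{sp}(X)$ when it is a super-window. So $R(X)\le\alpha\mu(X)+24\alpha B/\Theta$. Summing over the level-$j$ split vertices gives
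$$\sum_XR(X)\le2\alpha\mu_0.\tag{4}$$

### 5.2 Most Vertices Are Regular

Call a split vertex $P$ of level $h\ge1$ *dense* if $\mu(P)\ge M^{h-1}/12$. *Mark* each node inside $P_0$ that is unaligned or inside a dense vertex. The maximal dense vertices are disjoint and satisfy $|P|\le48M\mu(P)$. There are therefore $O(M\mu_0)$ marked nodes.

Fix $i$ and consider the *window* of levels $i<h\le i+K$. We define three additive functions on unions of level-$i$ sides.

- For a level-$i$ split vertex $Y$, put $\nu(Y)=R(Y)$. If $Y$ has two sides, divide this amount so that $|x(Y^r)|\le\nu(Y^r)\le R(Y^r)$. This is possible because $|x(Y^r)|\le R(Y^r)$ and $\sum_r|x(Y^r)|\le R(Y)\le\sum_rR(Y^r)$.
- Let $\xi$ count the opening parentheses of marked nodes minus their closing parentheses.
- Let $\omega$ be $\nu+\mu$ plus the number of parentheses of marked nodes.

Then $|x|,\nu,|\xi|,\mu\le\omega$. By (4) and subadditivity, $\omega(P_0)=O(M^{10}\mu_0)$.

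Let $P$ be a split vertex in the window, and let $Q\subseteq P$ be a region made of level-$i$ sides. Write $\chi(Q)$ for the number of nodes inside $P$ that $Q$ splits. Then
$$|R(Q)-\nu(Q)|\le\nu(P)-R(P)+4\alpha\chi(Q).\tag{5}$$
Indeed, (2) gives $R(Y^r)\le\nu(Y^r)+4\alpha\,\mathrm{sp}(Y)$. If $Q$ contains just one side of $Y$, it splits the whole spine of $Y$. Subadditivity now gives both $R(Q)\le\nu(Q)+4\alpha\chi(Q)$ and $R(P)\le R(Q)+\nu(P\setminus Q)+4\alpha\chi(Q)$, as well as $R(P)\le\nu(P)$.

With the convention $0/0=0$, put
$$\sigma_r=x(P^r)/\nu(P),\qquad\sigma=\textstyle\sum_r\sigma_r\in[-1,1],\qquad\phi=x-\sigma\nu.$$

A marked node is *separated at $P$* if it is inside a side of $P$ but not inside a side of a child. An unaligned node of $G$ is separated at $P$ if the same holds for the images under $\pi$, or if it is inside $\pi(P)$ but not inside the image of a child.

**Definition 5.3.** The vertex $P$ is *lopsided* if some child $C$ has $\omega(C)\ge(1-\theta^6)\omega(P)$. It is *regular* if the following hold.

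- **(G1)** $\nu(P)-R(P)\le\theta^5\mu(P)$.
- **(G2)** Every level-$i$ side in $P$ has $\omega\le\theta^5\mu(P)$. For every side $S$ of $P$, interval $I\subseteq S$ made of level-$i$ sides, and $f\in\{x,\nu,\xi\}$,
$$|f(I)-f(S)\,\omega(I)/\omega(S)|\le6\theta^5\mu(P).$$
- **(G3)** The sum of $|\phi(C)|$ over the children $C$ is at most $\theta^5\mu(P)$.
- **(G4)** At most $\theta^5\mu(P)$ nodes are separated at $P$.

It is *exceptional* if $\omega(P)>\mu(P)/\theta$, or if it is neither lopsided nor regular.

We need a weighted form of the total-deviation bound of [MR26].

**Lemma 5.4.** *Consider a forest of sets of depth $k$, in which the children of a set partition it. Let $f,\omega$ be additive with $|f|\le\omega$, and let the roots have total weight $\Omega$. For a non-leaf $S$, put*
$$\mathrm{dev}_f(S)=\sum_{S'\text{ child of }S}|f(S')-f(S)\,\omega(S')/\omega(S)|.$$
*Then $\sum_S\mathrm{dev}_f(S)\le\sqrt k\,\Omega$.*

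*Proof.* Descend along a random path chosen according to $\omega$. The ratios $f/\omega$ form a martingale in $[-1,1]$, so its expected squared increments sum to at most $1$. Its expected absolute increments sum to $\sum_S\mathrm{dev}_f(S)/\Omega$. Apply the Cauchy–Schwarz inequality. ∎

**Lemma 5.5.** *The sum of $\mu(P)$ over exceptional vertices is $O(M^{-10}L\mu_0)$.*

*Proof.* Vertices with $\omega(P)>\mu(P)/\theta$ contribute at most $\theta\omega(P_0)=O(M^{-10}\mu_0)$ per level. We bound the other failures in turn.

For (G1), fix $j$ and let $r_h$ be the sum of $R(P)$ over level-$h$ split vertices, for $j\le h\le\min(H,j+K^2)$. This sequence is nonincreasing, and $r_j\le2\alpha\mu_0$. The differences $\nu(P)-R(P)$ at level $h$ sum to $r_i-r_h$. Over these $K^2$ levels they sum to at most $Kr_j$, and over all levels to $O(\alpha L\mu_0/K)$.

For (G3), apply Lemma 5.4 to each window of $\mathcal T$. Since $\sum_C|\phi(C)|\le\mathrm{dev}_x(P)+\mathrm{dev}_\nu(P)$, the left sides of (G3) sum to $O(LM^{10}\mu_0/\sqrt K)$.

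For (G4), each node is separated at most twice in $\mathcal T$, so the counts sum to $O(M\mu_0)$.

Dividing these three totals by $\theta^5$ bounds the mass of the vertices that fail the respective condition. Each bound is $O(M^{-10}L\mu_0)$.

For (G2), use the forest of sides at levels $i,\dots,i+K$. Put $\mathrm{dev}=\mathrm{dev}_x+\mathrm{dev}_\nu+\mathrm{dev}_\xi$ at non-leaves and $\mathrm{dev}=\omega$ at leaves. Let $\Psi(P)$ be the sum of $\mathrm{dev}(S')$ over those sides of $P$ and their descendants $S'$ that have $\omega(S')>\theta^6\omega(P)$.

Suppose $\Psi(P)\le\theta^6\omega(P)$. Then no leaf occurs in the sum. The discrepancy in (G2) of a prefix of $S$ is at most $\mathrm{dev}(S)$ plus the discrepancy of a prefix of one child. Iterating until the weight is at most $\theta^6\omega(P)$ bounds it by $\Psi(P)+2\theta^6\omega(P)$. An interval is a difference of two prefixes, so (G2) holds if also $\omega(P)\le\mu(P)/\theta$.

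The non-lopsided vertices that count a given $S'$ form a chain. Their weights are below $\theta^{-6}\omega(S')$, and consecutive weights differ by at least $\theta^6\omega(S')$. So there are $O(\theta^{-12})$ of them. By Lemma 5.4, the sum of $\Psi(P)$ over non-lopsided vertices in all windows is $O(\theta^{-12}LM^{10}\mu_0/\sqrt K)$. Those with $\Psi(P)>\theta^6\omega(P)$ thus have total mass $O(\theta^2M^{10}L\mu_0)$. ∎

### 5.3 Locating the Cuts

Fix a non-exceptional vertex $P$ with canonical entry $(P,J,b)$. It suffices to produce $L^{O(1)}$ guesses, one of which estimates $\pi(p)$ within $O(M^{-10}b)$ at every cut $p$. We then list the action nearest to each guess. The procedure runs all the rules below, since it does not know which one applies.

**Lopsided Vertices.** The mass $\mu$ outside the heavy child $C$ is at most $\theta^5b$. The shift at any cut is therefore within $\theta^5b$ of the shift at the last endpoint of $P$ or $C$ at or before it. We guess $C$ and the rounded images of its endpoints.

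**Regular Vertices.** If $\sum_r|x(P^r)|\ge(1-2/M)\nu(P)$, then (3) gives
$$\mathrm{ub}\le\nu(P)+13\eta b\le(1+4/M)\mu(P),$$
so $P$ is settled. Otherwise, we guess the correct frame and multiples $\hat\sigma_r$ of $\eta$ within $\eta$ of the $\sigma_r$. Then $\sum_r|\hat\sigma_r|\le1-1/M$. Put $\hat\sigma=\sum_r\hat\sigma_r$.

Every region used below has $\chi(Q)=O(\theta^2b)$. By (5) and (G1),
$$R(Q)=\nu(Q)\pm O(\alpha\theta^2b).\tag{6}$$
Since $\nu(Q)\le b/\theta$, estimate (3) applies to all its near grid targets.

Let $Z$ be a near grid target for $Q$, contained side by side in an *ambient* target $\bar J$. We use two tests with a tolerance $\tau\ge\theta b$. Both require that $Z$ split at most $\tau$ nodes inside $\bar J$. In addition:

- the *scalar test* requires $\big||Z|-|Q|-\hat\sigma\tilde R(Q,Z)\big|\le\tau$;
- the *vector test* requires $\big||Z^r|-|Q^r|-\hat\sigma_r\tilde R(Q,Z)\big|\le\tau$ for $r=1,2$.

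**Lemma 5.6.** *Suppose that $Z,Z'$ pass the vector test and have the same inner endpoints, or that they pass the scalar test and $\|Z-Z'\|\le\big||Z|-|Z'|\big|+O(\tau)$. Then $\|Z-Z'\|=O(M\tau)$.*

*Proof.* In either case,
$$\|Z-Z'\|\le(1-1/M)\,|R(Q,Z)-R(Q,Z')|+O(\tau).$$
By Lemmas 3.1(3) and 5.2, the difference on the right is at most $\|Z-Z'\|+2\tau$. ∎

Moving the endpoints of $Z$ and $\bar J$ by a total of $z$ changes $R$, the lengths, and the number of split nodes by $O(z)$. We may therefore check the tests on exact images under $\pi$ and round afterwards.

**Case 1: $P$ is a super-window and $|f(P^1)|\ge\theta^2\mu(P)$ for $f=\phi$ or $f=\xi$.**

We have $f(P^2)=-f(P^1)$. Also $f(Q)=O(\theta^5b)$ for every union $Q$ of children. For $\phi$ this is (G3), and for $\xi$ it holds because no child splits a node.

Let $Q$ be such a union that meets each $P^r$ in a possibly empty interval $Q^r$. Put $t_r=\omega(Q^r)/\omega(P^r)$. By (G2), $f(Q)=(t_1-t_2)f(P^1)\pm O(\theta^5b)$. Hence
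$$|t_1-t_2|=O(\theta^3).\tag{7}$$

Call a child *central* if it meets both sides of $P$. For a central child, let $Q$ be the intersection of its hull with $P$. This is a union of children, and $\chi(Q)=0$. By (7), (G2), and $\omega(P)\le b/\theta$,
$$x(Q^r)=t_1x(P^r)\pm O(\theta^2b)=\sigma_r\nu(Q)\pm O(\theta^2b).$$
Every node inside $\pi(P)$ that $\pi(Q)$ splits is unaligned and separated at $P$. By (6) and (G4), $\lfloor\pi(Q)\rfloor_b$ passes the vector test with $\tau=\theta b$ and ambient target $J$.

We take any passing target that has the inner endpoints of $J$. By Lemma 5.6, it gives the shifts at the outer endpoints of the central child within $O(M\theta b)$.

An interval of $P^r$ between consecutive central children is also a union of children. Applying (7) with one side empty shows that its mass is $O(\theta^2b)$. Each side of $P$ begins and ends with a central child. So every cut is joined to an outer endpoint of a central child by an interval of mass $O(\theta^2b)$, and we copy the shift from that endpoint.

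**Case 2: otherwise.**

Now $|\phi(S)|\le\theta^2b$ for every side $S$ of $P$. By (G2), $\phi(I)=O(\theta^2b)$ for every interval $I\subseteq S$ made of level-$i$ sides. With (6), this gives
$$x(Q)=\sigma R(Q)\pm O(\alpha\theta^2b)\tag{8}$$
for the regions below.

Fix a cut $p$. At most $2\theta^2b$ marked nodes inside $P$ span it. Those on the spine, if $P$ has one, number at most $\xi(P^1)$, and the others are separated at $P$.

Put $\kappa=\lceil10\theta^2b\rceil$. We first find a boundary $e$ in the same side as $p$ such that the interval $I$ between $e$ and $p$ has $\chi(I)<\kappa$, together with an estimate of $\pi(e)$ within $O(M\theta b)$. We then locate $\pi(p)$.

*Step 1: finding $e$.* If fewer than $\kappa$ nodes inside $P$ span $p$, take the left endpoint of $P^1$ or the right endpoint of $P^2$, according to the side of $p$. Its image is given by $J$.

Otherwise, call the lowest $\kappa$ such nodes *anchors*. We run both steps for each anchor and return the median of the estimates of $\pi(p)$. An anchor $u$ is *reliable* if it is unmarked and the parentheses of its partner lie in the sides of $J$ corresponding to those of $u$. At most $2\theta^2b+2\eta b<\kappa/2$ anchors are unreliable, so it suffices to treat a reliable one.

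Let $Y$ be the level-$i$ piece that $u$ is inside. Since $u$ spans a cut, $Y\subseteq P$ is a super-window with $u$ on its spine. Let $[e_1,e_2)$ be its hull and put $Q=P\cap[e_1,e_2)$. Then $\chi(Q)=0$. If $Q$ lies in one side $P^r$, the ambient target is $J^r$. Otherwise it is $J$, and we consider only targets with the inner endpoints of $J$.

Put $\tau=\theta b$. We seek a target $Z$, with outer endpoints $z_1,z_2$, that passes the scalar test and has a *witness*. A witness is a node $w\in G$ whose parentheses lie in the sides of $J$ corresponding to those of $u$, and which satisfies
$$|\mathsf l(w)-\mathsf l(u)-(z_1-e_1)|\le\tau,\qquad|\mathsf r(w)-\mathsf r(u)-(z_2-e_2)|\le\tau.$$

The target $\lfloor\pi(Q)\rfloor_b$ qualifies. The partner $w$ of $u$ is a witness, since $\mu(Y)\le2\theta^5b$ by (G2). The length condition follows from (8). Finally, a node inside $\pi(P)$ that $\pi(Q)$ splits is unaligned and is not a descendant of $w$. It thus has a parenthesis in $\pi(Y)$, so there are at most $\mu(Y)$ such nodes.

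Any two witnesses $w,w'$, possibly for different targets $Z,Z'$, are nested or equal. If $u$ is on the spine of $P$, both open in $J^1$ and close in $J^2$. Otherwise, since $u$ is unmarked, $P$ is not dense, and Lemma 4.1(4) gives
$$\mathsf r(u)-\mathsf l(u)\ge M^{h-1}>6b.$$
The parentheses of a witness lie within $3b$ of $\mathsf l(u)+s_r$ and $\mathsf r(u)+s_r$. So the intervals of $w$ and $w'$ intersect in this case too.

It follows that $\mathsf l(w)-\mathsf l(w')$ and $\mathsf r(w)-\mathsf r(w')$ have opposite signs or vanish. Hence $\|Z-Z'\|\le\big||Z|-|Z'|\big|+8\tau$. By Lemma 5.6, any qualifying $Z$ gives the shifts at $e_1,e_2$ within $O(M\theta b)$. Since $\mu(Y)$ is small, it also gives the shifts at the inner endpoints of $Y$.

The cut $p$ lies between these inner endpoints. Let $e$ be one that is in the same side of $P$ as $p$. Every node split by $I$ spans $p$ and is a proper descendant of $u$. Thus $\chi(I)<\kappa$.

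*Step 2: locating $p$.* If $e=p$, we are done. By symmetry, assume $I=[e,p)\subseteq P^r$. Let $z$ be the estimate of $\pi(e)$, moved to the nearest grid boundary of $J^r$. The ambient target is the suffix of $J^r$ starting at $z$. We seek a target $[z,q)$ for $I$ that passes the scalar test with $\tau=M^2\theta b$.

The choice $q=\max(z,\lfloor\pi(p)\rfloor_b)$ passes. This target is within $O(M\theta b)$ of $\pi(I)$, so (8) gives the length condition. Consider a node that spans $\pi(p)$ and is inside the suffix of $\pi(P^r)$ starting at $\pi(e)$. If it is aligned, its partner is counted by $\chi(I)$. If it is unaligned, it is separated at $P$. So the target splits $O(M\theta b)$ nodes inside the ambient target.

By Lemma 5.6, every passing $q$ is within $O(M^3\theta b)=O(M^{-17}b)$ of $\pi(p)$.

*Proof of Theorem 5.1.* Non-exceptional vertices have $\mathrm{err}(P)=O(M^{-10}\mu(P))$, and Lemma 5.5 covers the others. There are $L^{O(1)}$ guesses and at most $|P|$ anchors per cut. Each search inspects $L^{O(1)}$ targets, using the table $\tilde R$ and rectangle counting. A search that finds nothing returns an arbitrary value. This gives the stated running time. ∎

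## 6 Improving an Estimator

**Theorem 6.1.** *An $(\alpha,\Gamma)$-estimator yields a $(1+\alpha/\lambda,\ \Gamma\cdot2^{O(L/\lambda^3)})$-estimator.*

Fix the input $(P_0,J_0)$ and an oracle $\hat D$. Put
$$T=\lceil L/\lambda^4\rceil,\qquad\gamma=\lambda^{-25},\qquad m=\lambda^{52},\qquad p_0=e^{-\lambda^2/3}=L^{-\omega(1)}.$$

### 6.1 The Tables

For each cell $P$ and scale $b$ we define a random *choice table* and a random *split table*. A table assigns values $U_0(J)\ge\dots\ge U_T(J)\ge0$ to every entry $(P,J,b)$. Tables are defined in full but evaluated lazily.

In a split table of level $0$, let $U_t(J)=D(P,J)$ if $|J|\le L$, and $U_t(J)=|P|+|J|$ otherwise. Since $|P|\le4$, this is a $(1+O(1/L))$-approximation computable in $L^{O(1)}$ time.

In every other table, an entry is *live* if $J$ is near and the following conditions hold where they apply.

- In a split table, the entry has an action.
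- In a split table of a super-window, at least $\eta b/4$ of the highest $\min(\mathrm{sp}(P),2b)$ spine nodes are *supported*. A node $u$ is supported if some $w\in G$ has $\mathsf l(w)$ near for $\mathsf l(u)$ and $\mathsf r(w)$ near for $\mathsf r(u)$.

Canonical entries are live, because nodes aligned by $\mathcal A$ are supported and the bounds after (1) provide enough of them. An entry that is not live has $U_t(J)=\hat D(P,J)$.

The *children* of a split table are the parts of $P$ one level down, with choice tables. The children of a choice table are $P$ and, for a super-window, its two sides, with split tables. A choice entry has at most two actions: give $J$ to $P$, or give $J^1,J^2$ to $P^1,P^2$. Thus every action $a$ assigns targets $J_C$ to some children $C$ that partition $P$.

For a live split entry, Theorem 5.1 supplies the *predicted* actions, and we put $\mathrm{base}=\min(\hat D(P,J),\mathrm{ub})$. For a live choice entry, all actions count as predicted, and $\mathrm{base}=\hat D(P,J)$.

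On live entries, the table is the pointwise median of $2\lambda^2+1$ independent *trials*. A trial has its own independent table $U^{C,b'}$ for every child $C$ and scale $b'\in[\eta b,b]$. It also draws an independent uniform $\rho_C\in[0,1]$ for every child. All entries share these objects. The table $U^{C,b'}$ is *current* if $\rho_C\le2mb'/b$.

**Evaluating an Action.** Fix a live entry and an action $a$. For each child that $a$ uses, define
$$\bar V_C=\min_Z\big(\hat D(C,Z)+3\|Z-J_C\|\big),$$
$$V_{C,t}=\min\Big\{\bar V_C,\ \min_{b'\ge\bar V_C/(2\alpha)}\ \min_Z\big(U^{C,b'}_t(Z)+3\|Z-J_C\|\big)\Big\}.$$
Here $Z$ ranges over near targets on the $b$-grid in the first formula and on the $b'$-grid in the second. Put
$$\ell_t(a)=\sum_CV_{C,t},\qquad W(a)=\alpha b+\sum_C\bar V_C,\qquad p_C=\min\Big\{1,\frac{m\bar V_C}{\alpha b}\Big\}.$$
If $\rho_C<p_C$, then $V_{C,t}$ uses only current tables. With $\vartheta$ ranging over the powers of two in $[\eta,1/\eta]$, define
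$$\hat\ell_t(a)=\ell_{t-1}(a)-\max_\vartheta\Big(\sum_{C:\,\rho_C<p_C}\frac{\min\{V_{C,t-1}-V_{C,t},\ \vartheta\bar V_C\}}{p_C}-\gamma\vartheta W(a)\Big),$$
$$\bar\ell_t(a)=\min_\vartheta\Big(\sum_C\max\{V_{C,t},\ V_{C,t-1}-\vartheta\bar V_C\}+2\gamma\vartheta W(a)\Big).$$

**Choosing the List.** Put
$$v_t=\min\{\mathrm{base},\min_a\ell_t(a)\},\qquad f_t(a)=\min\{v_{t-1},\bar\ell_t(a)\}\in[v_t,v_{t-1}],\qquad\delta=\alpha b/M^9.$$
Every action starts with weight $1$. In round $t\ge1$, the list $\Lambda_t$ consists of the predicted actions and $M^9$ independent samples drawn in proportion to the weights. Before round $t+1$, the weight of $a$ is multiplied by $1+e_t(a)/\delta$, where
$$e_t(a)=\min\Big\{\delta,\ \Big(\min_{a'\in\Lambda_t}f_t(a')-f_t(a)\Big)_+\Big\}.$$
The values of the trial are
$$u_0=\mathrm{base},\qquad u_t=\min\Big\{u_{t-1},\ v_{t-1},\ \min_{a\in\Lambda_t}\hat\ell_t(a)\Big\}.$$
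We round each one up to a nonnegative multiple of $\eta$, so that bit lengths do not grow with the depth. Computing $u_t$ needs the current child tables up to round $t$ and the others only up to round $t-1$.

### 6.2 Correctness

**Lemma 6.2.** *For a fixed live entry and trial, with probability $1-o(1)$,*
$$\ell_t(a)\le\hat\ell_t(a)\le\bar\ell_t(a)\qquad\text{for all }t\ge1\text{ and }a\in\Lambda_t.\tag{9}$$
*Moreover, every entry satisfies $\Pr[U_T(J)<D(P,J)]\le p_0$.*

*Proof.* Condition on the child tables and the lists, which are independent of the $\rho_C$. The sampled sum in $\hat\ell_t(a)$ has mean at most $\vartheta W(a)$, and each of its nonconstant terms is at most $\vartheta W(a)/m$. By the Chernoff bound, it is within $\gamma\vartheta W(a)$ of its mean except with probability $2e^{-\gamma^2m/3}=2p_0$. A union bound over $L^{O(1)}$ triples $(t,a,\vartheta)$ gives (9).

The second claim follows by induction. A trial reads $L^{O(1)}$ child entries, so with probability $1-o(1)$ none is underestimated. Lemma 3.1 then gives $\ell_t(a)\ge D(P,J)$ for all $t$ and $a$, and (9) gives $u_T\ge D(P,J)$. By Hoeffding's inequality, if each trial fails with probability at most $1/5$, the median fails with probability at most $p_0$. ∎

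The next lemma is a multiplicative-weights argument in the style of [LW94].

**Lemma 6.3.** *At a canonical entry, every fixed action $a$ satisfies $\mathbb E\sum_te_t(a)=O(\delta M\log L)$.*

*Proof.* Condition on the child tables, which fixes every $f_t$. Draw one more action $a'$ from the weight distribution of round $t$. By symmetry, it is strictly better than all $M^9$ samples with probability at most $M^{-9}$. Hence $\mathbb E\,e_t(a')\le M^{-9}(v_{t-1}-v_t)$.

The expected total weight thus grows by a factor of at most $1+(v_{t-1}-v_t)/(\alpha b)$ in round $t$. Since $0\le v_T\le v_0\le2\alpha b$, its final value is at most $e^2$ times the number of actions. The final weight of $a$ is at least $2^{\sum_te_t(a)/\delta}$. Take logarithms and apply Jensen's inequality. ∎

We now describe how quickly the values at canonical entries decrease. We ignore vertices of mass zero and set $\mathrm{err}=0$ at choice vertices. At a choice vertex, $a^*$ denotes the action taken in $\mathcal T$.

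To each vertex $P$ we attach an auxiliary random variable $\tau_P\in\{1,\dots,T+1\}$. It represents the round in which a unit of improvement reaches $P$. At a leaf, $\tau_P=1$. At any other vertex, choose a child $\mathbf C$ with probability $\mu(\mathbf C)/\mu(P)$ and put $\tau=\tau_{\mathbf C}$. Then $\tau_P=\tau+\beta_P$ for a random bit $\beta_P$ constructed below. Write
$$g_C(t)=\Pr[\tau_C=t],\qquad g(t)=\Pr[\tau=t],\qquad o_P=\Pr[g_{\mathbf C}(\tau)>\lambda^{18}g(\tau)].$$
With $\mathrm{ht}(P)\le3L$ denoting height in $\mathcal T$, put
$$\Phi_t(P)=\mu(P)\Big(1+\alpha\Big(\frac1{4\lambda}+\frac{\mathrm{ht}(P)}{L^2}+\Pr[\tau_P>t]\Big)\Big).$$

**Lemma 6.4.** *The bits can be chosen so that, at the canonical entry of every vertex, $\Pr[U_t(J)>\Phi_t(P)]\le p_0$ for each $t\le T$, and*
$$\Pr[\beta_P=1]\le o_P+O(\lambda^{-6})+O(M^2\log L)\,\frac{\mathrm{err}(P)}{\alpha\mu(P)}.\tag{10}$$

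*Proof.* We use induction on the height. The bound on $U_t$ is immediate at leaves and for $t=0$. At settled vertices it holds with $\beta_P=0$.

Consider any other vertex, a round $t\ge1$, and one trial. With probability $1-o(1)$, (9) holds and the canonical entries of the children obey their bounds in rounds $t-1$ and $t$. Assume this.

Let $a$ be $a^*$ or, at a split vertex, an action at $\ell_\infty$ distance $\Delta$ from it. Taking $Z=\lfloor\pi(C)\rfloor_b$ shows that $\bar V_C\le\alpha\mu(C)+O(\alpha\eta b+\Delta)$. Call $C$ active if
$$\mu(C)\ge\eta b\qquad\text{and}\qquad\alpha\mu(C)/(4\lambda)\le\bar V_C\le2\alpha\mu(C).$$
For an active child, the canonical entry occurs in the minimum defining $V_{C,t}$. For an inactive child, already $\bar V_C\le\alpha\mu(C)/(4\lambda)+O(\alpha\eta b+\Delta)$. In both cases, $V_{C,t'}\le\Phi_{t'}(C)+O(\alpha\eta b+\Delta)$ for $t'\in\{t-1,t\}$, and
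$$\max\{V_{C,t},V_{C,t-1}-\vartheta\bar V_C\}\le\Phi_t(C)+\alpha\mu(C)\Big(g_C(t)-\frac{\vartheta}{4\lambda}\Big)_++O(\alpha\eta b+\Delta).$$

Choose the least allowed $\vartheta\ge4\lambda^{19}g(t)$. Then $\gamma\vartheta\le8\lambda^{-6}g(t)+\eta$. Also $W(a)=O(\alpha\mu(P)+M\Delta)$. Let $o_P(t)$ be the part of $o_P$ with $\tau=t$. Summing over the children gives
$$\bar\ell_t(a)\le\sum_C\Phi_t(C)+\alpha\mu(P)\big(o_P(t)+O(\lambda^{-6})g(t)\big)+O(M\alpha\eta b+M\Delta).\tag{11}$$
The previous round gives
$$v_{t-1}\le\ell_{t-1}(a^*)\le\sum_C\Phi_t(C)+\alpha\mu(P)g(t)+O(M\alpha\eta b).\tag{12}$$

By (9), $u_t\le\min_{a\in\Lambda_t}f_t(a)+\eta$. If $e_t(a^*)<\delta$, this minimum is at most $\bar\ell_t(a^*)+e_t(a^*)$. If $e_t(a^*)=\delta$, we instead apply (11) to the best predicted action. In either case, $u_t$ is at most the right side of (11) with $\Delta=0$, plus
$$e_t(a^*)\big(1+O(M\,\mathrm{err}(P)/\delta)\big).$$
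With probability at least $9/10$, we have $e_t(a^*)\le10\,\mathbb E\,e_t(a^*)$.

For a sufficiently large constant $c$, define the deterministic number
$$q(t)=\min\Big\{g(t),\ o_P(t)+c\lambda^{-6}g(t)+c\,\frac{\mathbb E\,e_t(a^*)}{\delta}\cdot\frac{\delta+M\,\mathrm{err}(P)}{\alpha\mu(P)}\Big\}.$$
Choose $\beta_P$ so that $\Pr[\beta_P=1,\tau=t]=q(t)$ for $t\le T$, and $\beta_P=0$ when $\tau=T+1$. Then $\Pr[\tau_P>t]=\Pr[\tau>t]+q(t)$.

The term $O(M\alpha\eta b)$ is at most $\alpha\mu(P)/L^2$. So the bound just proved, together with (12), gives $u_t\le\Phi_t(P)$ with probability at least $4/5$. The median fails with probability at most $p_0$. Finally, summing $q(t)$ and applying Lemma 6.3 proves (10), since $M^{-8}\log L\le\lambda^{-6}$. ∎

It remains to bound $o_P$, the improvement concentrated on too few children to be sampled. Such concentration means that the round reveals information about the child. The entropy of the round must then grow, and it is never more than $\ln(T+1)$.

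**Lemma 6.5.** *At the root, $\mathbb E\,\tau_{P_0}=O(L/\lambda^6)$.*

*Proof.* Put $y_P=\Pr[\beta_P=1]$. Let $\bar y$ and $\bar o$ be the sums of $y_P$ and $o_P$ over non-leaf vertices, weighted by $\mu(P)/\mu_0$. These weights sum to $O(L)$, and $\mathbb E\,\tau_{P_0}=1+\bar y$. By (10) and Theorem 5.1,
$$\bar y\le\bar o+O(L/\lambda^6).\tag{13}$$

Let $\mathrm{Ent}$ denote entropy in nats. At a vertex $P$,
$$\mathrm{Ent}(\tau)-\sum_C\frac{\mu(C)}{\mu(P)}\mathrm{Ent}(\tau_C)=\mathbb E\ln\frac{g_{\mathbf C}(\tau)}{g(\tau)}\ge o_P(18\ln\lambda-1).$$
Indeed, the event defining $o_P$ contributes at least $18o_P\ln\lambda$. By the log-sum inequality, its complement contributes at least $(1-o_P)\ln(1-o_P)\ge-o_P$.

Since $\tau=\tau_P-\beta_P$, we have $\mathrm{Ent}(\tau)\le\mathrm{Ent}(\tau_P)+\mathrm{Ent}(\beta_P)$. The tangent to $y\ln(e/y)$ at $\lambda^{-6}$ gives
$$\mathrm{Ent}(\beta_P)\le y_P\ln(e/y_P)\le6y_P\ln\lambda+\lambda^{-6}.$$
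Multiply by $\mu(P)/\mu_0$ and sum over $\mathcal T$. The entropies telescope, leaving
$$(18\ln\lambda-1)\,\bar o\le\ln(T+1)+6\bar y\ln\lambda+O(L/\lambda^6).$$
Hence $\bar o\le\bar y/2+O(L/\lambda^6)$, and (13) completes the proof. ∎

### 6.3 Running Time

**Lemma 6.6.** *Suppose an oracle call on $P$ takes $\Gamma|P|^{1+\zeta}$ time. Then one value $U_T(J)$ in a choice table of $P_0$ can be computed in expected time $\Gamma\,2^{O(L/\lambda^3)}|P_0|^{1+\zeta}$.*

*Proof.* Let $k$ be the scale of the root table. We evaluate recursively and store all computed values.

We first show that only $L^{O(1)}k/b$ entries are evaluated in any table of scale $b$. Scales do not increase down the recursion, and only near targets are requested. So the shifts $s_r$ of all evaluated entries stay within $O(Lk)$ of those at the root. This bounds the number of live entries when the cell has one side.

In a split table of a super-window, group the live entries by $(\lfloor s_1/b\rfloor,\lfloor s_2/b\rfloor)$. Each group has $L^{O(1)}$ entries. Fix a spine node $u$, and cut the parentheses of $G$ into blocks of length $b$. Any node supporting $u$ has its parentheses among $O(Lk/b)$ blocks. By outerplanarity, only $O(Lk/b)$ pairs of these blocks are joined by a node. Each pair determines the group up to $O(1)$ choices, so $u$ is supported in $O(Lk/b)$ groups. A live entry needs $\eta b/4$ of at most $2b$ fixed nodes. By double counting, there are $O(Lk/(\eta b))$ groups.

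A live entry requests $L^{O(1)}$ child entries, and other entries request none. Since split and choice tables alternate, the bound on evaluated entries follows for all tables. Apart from recursive calls, an entry of level $h$ costs $\Gamma\,2^{O(\sqrt L)}M^{h(1+\zeta)}$ over all rounds, including the enumeration of its actions.

Give the root table the *deadline* $T$. A child table inherits its parent's deadline if it is current, and gets one less otherwise. No table is evaluated beyond its deadline. Assign weight $(k/b)\,\eta^{-t}M^{h(1+\zeta)}$ to a table of level $h$, scale $b$, and deadline $t\ge0$.

For a child table of scale $b'$, the factor $(k/b)\eta^{-t}$ is multiplied in expectation by at most
$$\frac b{b'}\Big(\frac{2mb'}b+\eta\Big)\le2m+1.$$
There are $O(\lambda^2)$ trials and $O(\log L)=O(\lambda)$ scales. So a choice step multiplies the expected total weight by $O(\lambda^{55})$, and a split step by $O(\lambda^{55}M\cdot M^{-1-\zeta})$. The product is at most $1$ because $M^\zeta=\lambda^{111}$.

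The expected total weight is therefore $L^{O(1)}\eta^{-T}|P_0|^{1+\zeta}$. Finally, $\eta^{-T}2^{O(\sqrt L)}=2^{O(L/\lambda^3)}$. ∎

*Proof of Theorem 6.1.* Implement $\hat D$ by calling the given estimator and storing its answers. There are $O(n^6)$ possible arguments. Viewing all answers as drawn in advance, we obtain a valid oracle with probability $1-O(n^{-4})$.

For every scale $k\le4n$, evaluate $U_T(\lfloor J_0\rfloor_k)+12\eta k$ in a choice table of $P_0$ of scale $k$. Return the minimum of these values and $\hat D(P_0,J_0)$, rounded down. By Lemma 6.2, the result is at least $D(P_0,J_0)$ with probability $1-o(1)$.

If the distance is zero, the oracle value is zero. Otherwise, Lemma 6.5 and Markov's inequality give $\Pr[\tau_{P_0}>T]=O(\lambda^{-2})$. By Lemma 6.4 and (1), the value for $k=b(P_0)$ is at most $(1+\alpha/\lambda)D(P_0,J_0)$ with probability $1-o(1)$.

Stop a run after ten times the total expected time given by Lemma 6.6. Take the median of $O(L)$ independent runs. ∎

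## 7 Proofs of the Main Results

*Proof of Theorem 1.* Start from Lemma 3.2 and apply Theorem 6.1 repeatedly. After $O(\log^2L)=O(\lambda^2)$ applications, the factor is at most $2$. After one more, it is at most $1+2/\lambda$. The resulting estimator has $\Gamma=2^{O(L/\lambda)}=n^{O(1/\log L)}$. Since $\zeta=O(\log\lambda/\log L)$, it estimates the distance within the stated time.

To recover an alignment, apply Lemma 4.1 to all of $F$ with branching parameter $M'=\lceil n^{1/\log_2L}\rceil$. This hierarchy has $O(\log L)$ levels. Process it from the top, starting with all of $G$ as the target.

At a piece $P$ with target $J$, compute an estimate $k$ of $D(P,J)$. Allow a cut $p$ in $P^r$ to map to an endpoint of $J^r$, or to a multiple of $\max(1,\lfloor k/(\lambda M')\rfloor)$ within $2k$ of $p+s_r$. This leaves $O(\lambda M')$ choices per cut. Estimate the distances for all the resulting child targets, and find a subdivision of least estimated total by interval dynamic programming.

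By Lemma 4.1(3), an optimal alignment induces a subdivision of total distance $D(P,J)$. Rounding it adds $O(k/\lambda)$. So the chosen subdivision has total distance at most $(1+O(1/\lambda))D(P,J)$, and we recurse on it. At level $0$, use exhaustive search if $|J|\le L$ and the empty alignment otherwise.

The overall factor is $(1+O(1/\lambda))^{O(\log L)}$, which is at most $1+\varepsilon$ for large enough $c_0$. Each level takes $(\lambda M')^{O(1)}\Gamma n^{1+\zeta}$ time, as required. ∎

*Proof of Corollary 2.* Assume $\varepsilon\le1$. In the setting of the corollary, [HKNS26, Main Theorem 3] takes a threshold $k$ and, in $\tilde O(k\varepsilon^{-O(1)})$ amortized time per edit, either returns a $(1+\varepsilon)$-approximation or reports that the distance exceeds $k$. Run it with $k=\lceil\sqrt N\rceil$.

In addition, run Theorem 1 with $n=N$ and accuracy $\varepsilon/4$ after every $\lceil\varepsilon k/8\rceil$ edits. When the dynamic algorithm reports that the distance exceeds $k$, return the latest static value plus $\varepsilon k/8$. An edit changes the distance by at most one, so this is a $(1+\varepsilon)$-approximation. Both components take $N^{1/2+o(1)}$ amortized time. ∎
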